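\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ainf}{\mathbb{A}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\NL}{\operatorname{NL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Skeleta in mixed characteristic]{On the homotopy type of Berkovich spaces having regular models in mixed characteristic}
\author{Claude}
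\date{Autonomous unpublished manuscript}


\begin{abstract}
Berkovich and Thuillier proved that a non-archimedean analytic space deformation retracts onto its skeleton when the model is polystable, or is toroidal over a perfect field. We prove this for every regular model with strict normal crossing special fiber over a complete discrete valuation ring of residue characteristic $p>0$, with no condition on the multiplicities or on the residue field. We also show that the non-archimedean link of a regular local ring of residue characteristic $p$ has a canonical contraction. Hence, in mixed characteristic, the homotopy type of a dual complex is independent of the resolution, and dual complexes of quotient singularities, including wild ones, are contractible.
\end{abstract}

\maketitle

\section{Introduction}

This paper answers the following question affirmatively when the residue characteristic is positive (see Corollary \ref{cor-int:model}).

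\begin{prob}\label{prob:main}
Let $K$ be a complete discrete valuation field with valuation ring $\sO_K$. Let $X$ be a regular scheme, proper and flat over $\sO_K$, whose reduced special fiber is a strict normal crossing divisor. The dual complex of this divisor embeds in the Berkovich space $X_K^{\rm an}$ as the \textit{skeleton} $\Sk(X)$ (cf.\ \cite{KoS}\cite[\S3]{MN}). Is $\Sk(X)$ a strong deformation retract of $X_K^{\rm an}$\,?
\end{prob}

The case of curves is classical. Berkovich \cite{Ber} gave a positive answer for polystable models, in particular when the special fiber is reduced. Thuillier \cite{Thu} proved the analogous statement for toroidal embeddings over a perfect field, and Nicaise--Xu \cite{NX} applied it to degenerations in residue characteristic zero. These arguments rest on an infinitesimal action of a torus. In mixed characteristic, the model has local equations $\pi=ux_1^{N_1}\cdots x_r^{N_r}$. If $p$ divides all the $N_i$, it need not be log smooth over $\sO_K$, and there is no ground field over which one could work instead. Hrushovski--Loeser \cite{HL} retract $X_K^{\rm an}$, for $X_K$ projective, onto some finite complex, but their theorem does not identify its homotopy type with that of $\Sk(X)$. To our knowledge, Problem \ref{prob:main} was open in mixed characteristic.

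For a closed subset $Z$ of a Noetherian scheme $X$, let $V(X,Z)$ be the space of semivaluations on $X$ centered in $Z$ (cf.\ \S\ref{sec:val}). Our main result is as follows.

\begin{thm}(cf.\ Theorem \ref{thm:main})\label{thm-int:main}
Let $X$ be a regular scheme of finite type over a Noetherian local ring of residue characteristic $p>0$. Let $D$ be a strict normal crossing divisor on $X$, and $Z$ a union of strata of $D$ contained in the closed fiber. Then $V(X,Z)$ admits a strong deformation retraction onto its skeleton, which commutes with all automorphisms of $(X,D,Z)$.
\end{thm}

\begin{cor}(cf.\ Corollary \ref{cor:model})\label{cor-int:model}
Problem \ref{prob:main} has a positive answer whenever the residue characteristic is positive. In particular, the homotopy type of the dual complex of the special fiber depends only on $X_K$.
\end{cor}

The same construction has a local form. The \textit{non-archimedean link} $\NL(B)$ of a Noetherian local ring $(B,\fm)$ is the space of semivaluations $v$ on $B$ with $v(\fm)=1$ (cf.\ \cite{Fan}).

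\begin{thm}(cf.\ Theorem \ref{thm:link} and Corollary \ref{cor:dual})\label{thm-int:link}
Let $B$ be a Noetherian local domain of positive dimension and of residue characteristic $p>0$.
\begin{enumerate}
\item If $B$ is regular, then $\NL(B)$ is contractible, equivariantly for ${\rm Aut}(B)$.
\item Let $Y\to\Spec B$ be a proper birational morphism from a regular integral scheme whose reduced closed fiber is a strict normal crossing divisor. Then the homotopy type of the dual complex of this divisor depends only on $B$. It is contractible if $B=A^G$ for a finite group $G$ acting on a regular local ring $A$.
\end{enumerate}
\end{thm}

In characteristic zero, the independence in (2) is a consequence of weak factorization (cf.\ \cite{Ste}\cite{ABW}). For varieties over perfect fields it is due to Thuillier \cite{Thu}. For earlier results on quotient singularities, see Kerz--Saito \cite{KS}, de Fernex--Koll\'ar--Xu \cite{dFKX} and, for wild quotients of surfaces, Lorenzini \cite{Lor}. We use neither weak factorization nor resolution of singularities, and we make no claim about the existence of the models.

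Over a perfect field, Thuillier's homotopy sends $v$ to the semivaluation
\[
f\mapsto\min_{\alpha}\bigl(v(\partial^{(\alpha)}f)+|\alpha|t\bigr),
\]
where the $\partial^{(\alpha)}$ are logarithmic Hasse derivatives. In mixed characteristic one derivative is missing, namely the one in the direction of $p$. We supply it by deforming a point over Fontaine's ring $W(\sO_C^{\flat})$ instead of over $\sO_C$. At first order, this extra direction is familiar from Frobenius--Witt differentials \cite{Sai}. The closest precedent is Kedlaya's homotopy on the Berkovich space of a ring of Witt vectors \cite{Ked}, and our proof of continuity adapts his use of stable presentations.

The paper is arranged as follows. In \S\ref{sec:val}, we recall the space of semivaluations and its skeleton. In \S\ref{sec:chart}, we review Fontaine's ring and present $X$ locally in the form $R/(p-g)$. Such presentations of regular local rings are classical, and they also appear in the theory of prisms \cite{BS}. In \S\ref{sec:def}, we define the homotopy without coordinates and prove that it is continuous (cf.\ Proposition \ref{prop:flow}). In \S\ref{sec:retr}, we determine its endpoint and deduce the results above.

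\section*{Notation}

We fix a prime $p$. A \textit{semivaluation} on a ring $A$ is a map $v\colon A\to[0,\infty]$ with $v(0)=\infty$, $v(1)=0$, $v(fg)=v(f)+v(g)$ and $v(f+g)\ge\min(v(f),v(g))$. For an ideal $I$ we put $v(I)=\inf_{f\in I}v(f)$. We agree that $0\cdot\infty=0$.

If $D=\bigcup_i D_i$ is a strict normal crossing divisor on a regular scheme $X$, we put $D_J=\bigcap_{i\in J}D_i$ and $D_{\emptyset}=X$. A \textit{stratum} of $D$ is a connected component of some $D_J$. The dual complex of $D$ is denoted by $\Delta(D)$. K\"ahler differentials are taken over $\Z$.

\section{The space of semivaluations}\label{sec:val}

For an ideal $I$ of a Noetherian ring $A$, let $V(A,I)$ be the set of semivaluations $v$ on $A$ with $v(I)>0$, with the topology of pointwise convergence. For $\ep>0$, the subset
\[
V_{\ep}(A,I)=\{v\mid v(I)\ge\ep\}
\]
is compact Hausdorff, and the interiors of these subsets cover $V(A,I)$. On $V_\ep(A,I)$, the number $\min(v(f),n\ep)$ depends only on $f$ modulo $I^n$. Hence $V(A,I)$ is unchanged if $A$ is replaced by its $I$-adic completion.

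The \textit{center} of $v$ is the prime ideal $\{f\mid v(f)>0\}$, and $v$ extends to the local ring at its center. For $e\in A$, the space $V(A[1/e],I)$ is the closed subspace $\{v(e)=0\}$. Thus, for a closed subset $Z$ of a Noetherian scheme $X$, we obtain a space $V(X,Z)$ by gluing. A finite affine open cover $\{U\}$ of $X$ gives a finite closed cover $\{V(U,Z\cap U)\}$ of $V(X,Z)$.

Suppose now that $X$ is regular and that $Z$ is a union of strata of a strict normal crossing divisor $D$. Let $\eta\in Z$ be a generic point of $D_J$. Local equations $x_i$ of the $D_i$, $i\in J$, form a regular system of parameters of $\sO_{X,\eta}$. For $a\in(0,\infty]^J$, the formula
\[
v_{\eta,a}(f)=\sup\bigl\{s\mid f\in(x^{\beta}\,;\,a\cdot\beta\ge s)\,\sO_{X,\eta}\bigr\}
\]
defines the \textit{monomial semivaluation} with center $\eta$ and weights $a$.

\begin{definition}
The \textit{skeleton} $\Sk(X,D,Z)\subset V(X,Z)$ is the set of all the $v_{\eta,a}$. If $v\in V(X,Z)$ has center $P$, let $J=\{i\mid P\in D_i\}$, let $\eta$ be the generic point of the component of $D_J$ containing $P$, and let $a_i=v(x_i)$. Then $\eta\in Z$, and we put $\rho(v)=v_{\eta,a}$.
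\end{definition}

The map $\rho$ is the identity on the skeleton.

\section{The charts}\label{sec:chart}

Let $C$ be a complete algebraically closed valued field with value group $\R$ and residue field $\kappa$ of characteristic $p$. The characteristic of $C$ may be $0$ or $p$. Let $\sO_C^{\flat}=\varprojlim_{a\mapsto a^p}\sO_C$ be the tilt, with its surjective multiplicative map $a\mapsto a^{\sharp}$ to $\sO_C$, and put $\Ainf=W(\sO_C^{\flat})$. We use the following standard facts (cf.\ \cite[Chapters 1 and 2]{FF}).

\begin{enumerate}
\renewcommand{\labelenumi}{(W\arabic{enumi})}
\item The ring $\sO_C^\flat$ is the valuation ring of a complete algebraically closed field of characteristic $p$, with valuation $v(a)=v(a^\sharp)$ and residue field $\kappa$. The ring $\Ainf$ is a domain. If $0<v(\tau)<\infty$, it is $(p,[\tau])$-adically complete, and this topology is that of coordinatewise convergence of the expansions $\sum_jp^j[a_j]$.

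\item There is a surjective homomorphism $\theta\colon\Ainf\to\sO_C$ with $\theta([a])=a^{\sharp}$. Any element of $\ker\theta$ whose image in $W(\kappa)$ is $p$ generates $\ker\theta$.

\item Conversely, suppose that $C'$ is such a field of characteristic $p$, and that $\xi\in W(\sO_{C'})$ has image $p$ in the Witt ring of the residue field. Then $W(\sO_{C'})\to W(\sO_{C'})/\xi$ is the map $\theta$ of a field $C$ as above with $\sO_C^\flat=\sO_{C'}$.
\end{enumerate}

Next let $R$ be a ring and $I$ a finitely generated ideal containing $p$. We call a family $(x_i)_{i\in S}$ in $R$, possibly infinite, a \textit{system of coordinates} for $(R,I)$ if it has the following property.
\begin{itemize}
\item[(L)] Let $N$ be a nilpotent ideal of a ring $T$, let $R\to T/N$ be a homomorphism killing a power of $I$, and let $t_i\in T$ lift the images of the $x_i$. Then there is a unique lifting $R\to T$ with $x_i\mapsto t_i$.
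\end{itemize}
By filtering $N$, one sees that (L) holds if and only if $R$ is $I$-adically formally smooth over $\Z$ and the $dx_i$ form a basis of $\Omega^1_R\otimes R/I$. Property (L) is preserved by localizing $R$, by enlarging $I$ and by completing along $I$. If we divide $R$ by some of the coordinates, the others form a system of coordinates for the quotient.

For example, let $\Lambda$ be a Cohen ring of a field $k$ of characteristic $p$. Lifts of a $p$-basis of $k$ form a system of coordinates for $(\Lambda,(p))$ (cf.\ \cite[Theorems 26.5 and 28.10]{Mat}). Together with finite sets of variables $s$ and $y$, they form one for $(\Lambda[[s]][y],(p,s))$.

\begin{definition}\label{def:chart}
Let $X$ be a regular Noetherian scheme, $D$ a strict normal crossing divisor and $Z$ a closed subset. A \textit{chart} on an affine open $U\subset X$ consists of a Noetherian ring $R$, a family $(x_i)_{i\in S}$ in $R$, a finite subset $S'\subset S$, an ideal $\fz$ generated by monomials in the $x_i$, and an element $g\in\fz$, subject to the following conditions.
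\begin{enumerate}
\item $R$ is complete along $I=(p,\fz)$, and $(x_i)$ is a system of coordinates for $(R,I)$.
\item $A=R/(p-g)$ is identified with the completion of $\sO(U)$ along $Z$, and $\fz A$ is the ideal of $Z\cap U$.
\item The $x_i$ with $i\in S'$ map to equations in $\sO(U)$ of the components of $D\cap U$.
\end{enumerate}
The chart is \textit{logarithmic} if $\fz$ is generated by monomials in the $x_i$ with $i\in S'$.
\end{definition}

\begin{prop}\label{prop:chart}~
\begin{enumerate}
\item Let $X$ be the spectrum of a regular local ring of residue characteristic $p$, let $D=\emptyset$ and let $Z$ be the closed point. Then $X$ has a chart with $\fz=(x_1,\dots,x_d)$, where $x_1,\dots,x_d$ map to a regular system of parameters.
\item In the situation of Theorem \ref{thm-int:main}, every point of $Z$ has an affine neighborhood with a logarithmic chart.
\end{enumerate}
\end{prop}

\begin{proof}
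(1) By Cohen's structure theorem, the completed local ring is a quotient of $R=\Lambda[[x_1,\dots,x_d]]$. The kernel is a prime of height one. It contains an element $p-g$ with $g\in(x_1,\dots,x_d)$, which is a regular parameter of $R$ and hence generates it.

(2) Let $B$ be the base ring and let $P\in Z$. Take an affine neighborhood $U$ of $P$ and $h_1,\dots,h_d\in\sO(U)$ forming a regular system of parameters at $P$, such that $h_1,\dots,h_r$ define the components of $D\cap U$. After shrinking $U$, the radical ideal of $Z\cap U$ is generated by monomials $h^\beta$ in $h_1,\dots,h_r$. It contains the maximal ideal of $B$, and in particular it contains $p$.

Write $\sO(U)\otimes_B\widehat B=Q/\mathfrak{a}$ with $Q=\Lambda[[s]][y]$, and lift the $h_i$ to $Q$. Then $\mathfrak a$ contains an element
\[
E=p-g,\qquad g=\sum_\beta c_\beta h^\beta.
\]
Let $\fm$ be the maximal ideal of $Q_P$. We may assume $E\notin\fm^2$. Indeed, $p\notin\fm^2$, so that if $E\in\fm^2$, then one of the terms of $g$ is a unit times some $h_i$. In that case we adjoin a variable $y'$ to $Q$, add it to $\mathfrak a$, and replace the lift $h_i$ by $h_i+y'$.

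The ring $Q_P/\mathfrak a$ has the same completion as $\sO_{X,P}$, so it is regular. Hence $\mathfrak aQ_P=(E,g_1,\dots,g_c)$, where $E$, the $g_j$ and the $h_i$ form a regular system of parameters of $Q_P$. As $p=E+g$, the same is true of $p$, the $g_j$ and the $h_i$. Since $\kappa(P)$ is separable over $\F_p$, the map $\fm/(p,\fm^2)\to\Omega^1_Q\otimes\kappa(P)$ is injective (cf.\ \cite[Theorem 25.2]{Mat}). So the $dg_j$ and $dh_i$ are linearly independent at $P$.

After inverting an element of $Q$ which does not vanish at $P$, we have $\mathfrak a=(E,g_1,\dots,g_c)$, and we can exchange finitely many coordinates of $Q$ for the $g_j$ and $h_i$. Let $\fz$ be generated by the $h^\beta$, and let $R$ be the completion of $Q/(g_1,\dots,g_c)$ along $(p,\fz)$. This ideal contains $E$, hence also the variables $s$. We thus obtain a logarithmic chart on a smaller neighborhood of $P$.
\end{proof}

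\section{The deformation of a semivaluation}\label{sec:def}

Let $X$, $D$, $Z$ be as in Definition \ref{def:chart}, and let $v\in V(X,Z)$ have center $P$ of residue characteristic $p$. A \textit{realization} of $v$ is a homomorphism $\chi\colon\sO_{X,P}\to\sO_C$ which induces $v$, where $C$ is as in \S\ref{sec:chart}. Realizations exist, and any two of them become equal in a common extension of their fields.

\begin{definition}\label{def:deform}
Let $t\in(0,\infty]$. A \textit{$t$-deformation} of $\chi$ consists of the valuation ring $(T,w)$ of a complete real valued field, an $\Ainf$-algebra structure on $T$ with $w([a])=v(a)$ for all $a\in\sO_C^\flat$, and a homomorphism $\phi\colon\sO_{X,P}\to T$, such that
\begin{enumerate}
\renewcommand{\labelenumi}{(D\arabic{enumi})}
\item $w(\phi(f)-b)\ge t$ whenever $f\in\sO_{X,P}$ and $b\in\Ainf$ satisfy $\chi(f)=\theta(b)$;
\item $w(\phi(h)-[a])\ge v(h)+t$ whenever $h$ is a local equation of a component of $D$ through $P$ and $\chi(h)=a^\sharp$.
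\end{enumerate}
For $f\in\sO_{X,P}$, we define
\[
v_t(f)=\inf w(\phi(f)),
\]
where the infimum is over all $t$-deformations of $\chi$.
\end{definition}

The ring $T=\sO_C$ with $\phi=\chi$ is always a $t$-deformation. Taking $b$ to be a Teichm\"uller element in (D1), we find
\begin{equation}\label{eq:basic}
\min(w(\phi(f)),t)=\min(v(f),t),\qquad w(\phi(h))=v(h)
\end{equation}
for all $f$, and for all $h$ as in (D2). Moreover,
\begin{equation}\label{eq:mono}
v_{t'}\le v_t\le v_\infty=v\qquad\text{for }t'\le t.
\end{equation}

\begin{rem}\label{rem:def}
Condition (D1) says that, modulo the ideal $T_{\ge t}=\{w\ge t\}$, the structure map factors through $\theta$ and $\phi$ agrees with $\chi$. So one obtains the same notion if $\sO_{X,P}$ is replaced by $\sO(U)$ for an affine neighborhood $U$ of $P$, or by its completion along $Z$. Given (D1), it is enough to check (D2) for one pair $(h,a)$ for each component. Indeed, any other pair has the form $(eh,a'a)$ with $e$ a unit and $\chi(e)=a'^{\sharp}$.
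\end{rem}

The next proposition is the heart of the paper.

\begin{prop}\label{prop:flow}
Suppose that the affine open $U\subset X$ has a chart. Then for $v\in V(U,Z\cap U)$ and $t\in(0,\infty]$, the function $v_t$ is a semivaluation with the same center as $v$, and it is independent of the realization. The map
\[
V(U,Z\cap U)\times(0,\infty]\to V(U,Z\cap U)\,;\,(v,t)\mapsto v_t
\]
is continuous.
\end{prop}

We first set up some notation and prove two lemmas. Fix a chart, a realization $\chi$, and elements $x_i^\flat\in\sO_C^\flat$ with $(x_i^\flat)^\sharp=\chi(x_i)$. We regard $\chi$ and $\phi$ also as homomorphisms on $R$. By (L) and the completeness of $\Ainf$, there is a unique continuous homomorphism
\[
\iota\colon R\to\Ainf\qquad\text{with}\quad\theta\iota=\chi,\quad\iota(x_i)=[x_i^\flat].
\]
Since $\fz$ is generated by monomials of positive value, $\iota(g)$ maps to zero in $W(\kappa)$. By (W2), the element
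\[
\xi=\iota(p-g)
\]
generates $\ker\theta$. Put $\bar R=R/p$. Let $\chi^\flat\colon\bar R\to\sO_C^\flat$ be the reduction of $\iota$, and let $u$ be the induced semivaluation on $\bar R$. Then $u(x_i)=v(x_i)$, so that $u(\fz)=v(\fz)$.

Take variables $z_i$ for $i\in S$, and put
\[
\ell_i=
\begin{cases}
[x_i](1+z_i)& i\in S',\\
[x_i]+z_i& i\notin S',
\end{cases}
\qquad\text{in }W(\bar R)[z].
\]
Let $\bar R^{\rm perf}$ be the perfect closure of $\bar R$. Both $u$ and $\chi^\flat$ extend uniquely to it. So, for a $t$-deformation $T$, a polynomial $b\in W(\bar R^{\rm perf})[z]$ can be evaluated at any family $\zeta=(\zeta_i)$ in $T$. By (D1) and (D2), we can choose $\zeta$ such that
\begin{equation}\label{eq:zeta}
w(\zeta_i)\ge t,\qquad \phi(x_i)=\ell_i(\zeta)\qquad(i\in S).
\end{equation}

\begin{lem}\label{lem:generic}
There are a $t$-deformation and a family $\zeta$ as in (\ref{eq:zeta}) such that
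\begin{equation}\label{eq:gauss}
w\Bigl(\sum_\alpha[a_\alpha]\zeta^\alpha\Bigr)=\min_\alpha\bigl(v(a_\alpha)+|\alpha|t\bigr)
\end{equation}
for every finite sum with $a_\alpha\in\sO_C^\flat$. We call it the \textit{generic} $t$-deformation.
\end{lem}

\begin{proof}
If $t=\infty$, take $T=\sO_C$ and $\zeta=0$. Otherwise, choose $\tau\in\sO_C^\flat$ with $v(\tau)=t$. Let $\Ainf\langle Y\rangle$ be the $(p,[\tau])$-adic completion of $\Ainf[Y_i\,;\,i\in S]$, that is, the ring of series whose coefficients tend to zero. By (W1), such a series is divisible by $[\tau]$ if all its coefficients are, and the ideal $([\tau])$ is closed. Put $\zeta_i=[\tau]Y_i$. By (L), there is a homomorphism
\[
\psi\colon R\to\Ainf\langle Y\rangle\qquad\text{with}\quad\psi(x_i)=\ell_i(\zeta),\quad\psi\equiv\iota\bmod[\tau].
\]
It induces a map from $A$ to $T_0=\Ainf\langle Y\rangle/(\psi(p-g))$. The ideal $(\xi,[\tau])$ is open and $\psi(p-g)\equiv\xi$ modulo $[\tau]$. Hence
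\begin{equation}\label{eq:T0}
T_0/[\tau]=(\sO_C/\tau^\sharp)[Y].
\end{equation}

We claim that $[\tau]$ is not a zero divisor in $T_0$. Suppose that $[\tau]b=\psi(p-g)c$ in $\Ainf\langle Y\rangle$. Each coefficient $c_\alpha$ of $c$ satisfies $\xi c_\alpha=[\tau]d_\alpha$ for some $d_\alpha\in\Ainf$. Applying $\theta$, we get $d_\alpha\in(\xi)$, whence $c_\alpha\in([\tau])$. Thus $[\tau]$ divides $c$, and $b$ is a multiple of $\psi(p-g)$, as claimed. It follows that $[a]$ is not a zero divisor for any $a\ne0$, because it divides a power of $[\tau]$.

For $b\in T_0$, put $w(b)=\sup\{v(a)\mid b\in[a]T_0\}$. Suppose that $w(b)<\infty$. Divide $b$ by the largest possible power of $[\tau]$. The quotient has nonzero image in (\ref{eq:T0}), and we may divide further by $[a']$, where $a'^{\sharp}$ represents a coefficient of least value of this image. We obtain
\[
b=[a]b_1,\qquad\text{where $b_1$ has nonzero image in $\kappa[Y]$.}
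\]
For any expression of this form we have $w(b)=v(a)$, since $[a]$ is not a zero divisor. As $\kappa[Y]$ is a domain, $w$ is a semivaluation, and it satisfies (\ref{eq:gauss}). Let $T$ be the completed valuation ring of $w$, and let $\phi$ be induced by $\psi$. Then (D1) and (D2) hold by construction and Remark \ref{rem:def}.
\end{proof}

For $n\ge1$, property (L) lifts the projection $R\to\bar R/\fz^{np^n}$ to a homomorphism
\[
\Phi_n\colon R\to W_n(\bar R/\fz^{np^n})[z]/(z)^n\qquad\text{with}\quad\Phi_n(x_i)=\ell_i.
\]
An \textit{$n$-expansion} of $f\in R$ is a polynomial in $W(\bar R)[z]$ which maps to $\Phi_n(f)$. This notion depends only on the chart.

\begin{lem}\label{lem:expansion}
Let $\ep>0$ be a real number with $v(\fz)\ge\ep$ and $t\ge\ep$. For every $t$-deformation, with $\zeta$ as in (\ref{eq:zeta}), we have $w(p)\ge\ep$. If $b$ is an $n$-expansion of $f$, then
\[
w(\phi(f)-b(\zeta))\ge n\ep.
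\]
\end{lem}

\begin{proof}
We have $v(p)=v(g)\ge\ep$, so that $w(p)\ge\ep$ by (\ref{eq:basic}). A Witt vector $(a_j)\in W(\bar R)$ maps to $\sum_jp^j[\chi^\flat(a_j)^{1/p^j}]$ in $\Ainf$. If $a_j\in\fz^{np^n}$ for all $j<n$, its image in $T$ has value at least $n\ep$. Therefore $f\mapsto b(\zeta)$ is a well-defined homomorphism $R\to T/T_{\ge n\ep}$. It agrees with $\phi$ on the $x_i$. Modulo the nilpotent ideal $T_{\ge\ep}/T_{\ge n\ep}$, we have
\[
b(\zeta)\equiv[\chi^\flat(f)]\equiv\iota(f)\equiv\phi(f),
\]
the last congruence by (D1). The uniqueness in (L) gives the assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
Fix $\ep>0$, and consider the compact space
\[
M=V_\ep(\bar R,\fz)\times[\ep,\infty].
\]
Every $u\in V_\ep(\bar R,\fz)$ arises as above from some $v\in V_\ep(A,\fz)$. Indeed, choose a homomorphism $\chi^\flat\colon\bar R\to\sO_{C'}$ inducing $u$, lift it by (L) to $\iota\colon R\to W(\sO_{C'})$ with $\iota(x_i)=[\chi^\flat(x_i)]$, and apply (W3) to $\iota(p-g)$.

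Write a polynomial $b\in W(\bar R^{\rm perf})[z]$ as
\[
b=\sum_{j,\alpha}p^j[b_{j\alpha}]z^\alpha=b^\circ+pb',\qquad b^\circ=\sum_\alpha[b_{0\alpha}]z^\alpha,
\]
and define two functions of $(u,t)\in M$ by
\[
\mu(b)=\min_\alpha\bigl(u(b_{0\alpha})+|\alpha|t\bigr),\qquad
\gamma(b)=\min_{j,\alpha}\Bigl(u(b_{j\alpha})+|\alpha|t+\frac{j\ep}{2}\Bigr).
\]
They are continuous, since only finitely many terms can lie below a given bound. The homogeneity of the Witt polynomials gives
\[
\gamma(b+c)\ge\min(\gamma(b),\gamma(c)),\qquad\gamma(bc)\ge\gamma(b)+\gamma(c)
\]
(cf.\ \cite[\S4]{Ked}). Since $w(p)\ge\ep$, every $t$-deformation satisfies $w(b(\zeta))\ge\gamma(b)$.

Let us call $b$ \textit{stable} at $(u,t)$ if $\mu(b)<\gamma(b')+\ep$. This is an open condition on $M$. If it holds, then $w(pb'(\zeta))>\mu(b)$, and therefore
\begin{equation}\label{eq:stable}
w(b(\zeta))\ge\mu(b),\quad\text{with equality for the generic $t$-deformation.}
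\end{equation}

Now fix $f\in R$ and $n\ge1$. Write $g=\sum c_\beta x^\beta$ with $x^\beta\in\fz$. Let $G=\sum\tilde c_\beta\ell^\beta$, where $\tilde c_\beta$ is an $n$-expansion of $c_\beta$. Since $\ell^\beta\equiv[x^\beta]$ modulo $(z)$, we have $\gamma(G)\ge\ep$ on $M$. Also $G$ is an $n$-expansion of $g$, and $\phi(g)=p$, so that $w(p-G(\zeta))\ge n\ep$ by Lemma \ref{lem:expansion}. Let $b_0$ be an $n$-expansion of $f$, and put
\[
b_{k+1}=b_k^\circ+Gb_k'.
\]
These polynomials do not depend on $(u,t)$. For every $t$-deformation and every $k$, we have
\begin{equation}\label{eq:approx}
w(\phi(f)-b_k(\zeta))\ge n\ep.
\end{equation}
If $b_k$ is not stable at $(u,t)$, then at this point
\[
\gamma(b_{k+1})\ge\min\bigl(\mu(b_k),\gamma(b_k')+\ep\bigr)=\gamma(b_k')+\ep\ge\gamma(b_k)+\frac{\ep}{2}.
\]
So each point of $M$ falls under one of the following cases.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
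\item Some $b_k$ with $k<2n$ is stable. By (\ref{eq:stable}) and (\ref{eq:approx}), we have
\[
\min(v_t(f),n\ep)=\min(\mu(b_k),n\ep)
\]
on a neighborhood of the point.
\item $\gamma(b_{2n})\ge n\ep$. By (\ref{eq:approx}), the inequalities
\[
\min(\gamma(b_{2n}),n\ep)\le\min(v_t(f),n\ep)\le n\ep
\]
hold on all of $M$, and they are equalities at the point.
\end{enumerate}
In both cases, $\min(v_t(f),n\ep)$ is computed by the generic $t$-deformation, depends only on $(u,t)$, and is continuous at the point. Since $n$ is arbitrary, the same three statements hold for $v_t(f)$.

In particular, $v_t$ is a semivaluation. Its center is that of $v$ by (\ref{eq:basic}). Enlarging $C$ while keeping the $x_i^\flat$ does not change $u$, so $v_t$ is independent of the realization. Finally, the case $t=\infty$ shows that $u\mapsto v$ is a well-defined continuous surjection $V_\ep(\bar R,\fz)\to V_\ep(A,\fz)$. Hence
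\[
M\to V_\ep(A,\fz)\times[\ep,\infty]
\]
is a continuous surjection of compact Hausdorff spaces, and so a quotient map. Thus $(v,t)\mapsto v_t$ is continuous on its target. As $\ep$ is arbitrary, the proposition follows.
\end{proof}

\section{The retraction onto the skeleton and its applications}\label{sec:retr}

We can now state the main theorem in its precise form.

\begin{thm}\label{thm:main}
Let $X$, $D$, $Z$ be as in Theorem \ref{thm-int:main}. For $v\in V(X,Z)$, put $v_0=\rho(v)$. Then
\[
V(X,Z)\times[0,\infty]\to V(X,Z)\,;\,(v,t)\mapsto v_t
\]
is a strong deformation retraction onto $\Sk(X,D,Z)$. It commutes with the automorphisms of $(X,D,Z)$. We have $v_t\le v$ on the local ring at the center of $v$, with equality on local equations of the components of $D$.
\end{thm}

What remains is to understand the limit as $t$ tends to zero.

\begin{lem}\label{lem:limit}
In the situation of Theorem \ref{thm:main}, let $U$ have a logarithmic chart. For $v\in V(U,Z\cap U)$ and $f\in\sO(U)$, we have $\lim_{t\to0}v_t(f)=\rho(v)(f)$.
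\end{lem}

\begin{proof}
By (\ref{eq:mono}) and Proposition \ref{prop:flow}, the limit exists and defines a semivaluation $v_*$. Let $P$ be the center of $v$, and let $\rho(v)=v_{\eta,a}$, with $\eta\in D_J$ and $J\subset S'$. We have $\fz\subset(x_i\,;\,i\in J)$. Since the chart is logarithmic, (\ref{eq:basic}) shows that every $t$-deformation satisfies
\begin{equation}\label{eq:wp}
w(p)=w(\phi(g))\ge v(\fz),
\end{equation}
however small $t$ may be.

We first treat a finite sum $f=\sum_\beta e_\beta x^\beta$ over distinct $\beta\in\Z_{\ge0}^J$, where the $e_\beta\in\sO(U)$ do not vanish at $\eta$. Put $m=\min a\cdot\beta$. We claim that $v_*(f)=m$. The inequality $v_*(f)\ge m$ is clear, so we may assume $m<\infty$.

The maps $\Phi_n$ and $\chi^\flat$ induce a Taylor homomorphism
\[
\Theta\colon R\to\varprojlim_n\kappa[z]/(z)^n.
\]
It kills $p$ and the $x_i$ with $i\in J$. By the uniqueness in (L), its values do not involve the $z_i$ with $i\in J$. It induces a local homomorphism on the regular local ring $\sO_{D_J,P}$. The cotangent space of this ring injects into $\Omega^1_{D_J}\otimes\kappa(P)$, which has basis $(dx_i)_{i\notin J}$. So $\Theta$ sends a regular system of parameters to series whose linear parts are independent over $\kappa$. Looking at initial forms, we see that $\Theta$ is injective on $\sO_{D_J,P}$. In particular $\Theta(e_\beta)\neq0$.

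Choose $\varpi\in\sO_C^\flat$ with $v(\varpi)=m$, and let $\lambda_\beta\in\kappa$ be the residue of $(x^\flat)^\beta/\varpi$. The $\lambda_\beta$ are not all zero. The polynomials $(1+z)^\beta$ are linearly independent and involve only the $z_i$ with $i\in J$. Hence the series
\[
F=\sum_\beta\lambda_\beta\,\Theta(e_\beta)(1+z)^\beta
\]
is nonzero. Fix a monomial $z^\alpha$ occurring in it.

Let $t>0$ satisfy $(|\alpha|+1)t<v(\fz)$, and take $n$ with $nt>m+|\alpha|t$. Let $\tilde e_\beta$ be an $n$-expansion of a lift of $e_\beta$ to $R$. Then $b=\sum\tilde e_\beta\ell^\beta$ is an $n$-expansion of a lift of $f$. Its image in $\Ainf[z]$ has the form $[\varpi]c$, where $c$ maps to $F$ in $\kappa[z]/(z)^n$. Write $c=c^\circ+pc'$, with $c^\circ$ having Teichm\"uller coefficients. The coefficient of $z^\alpha$ in $c^\circ$ is a unit. For the generic $t$-deformation, (\ref{eq:gauss}) and (\ref{eq:wp}) give
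\[
w(c^\circ(\zeta))\le|\alpha|t<w(p).
\]
Thus $w(b(\zeta))\le m+|\alpha|t$. By Lemma \ref{lem:expansion} with $\ep=t$, we get $v_t(f)\le m+|\alpha|t$. Letting $t$ tend to zero proves the claim.

In particular, $v_*$ is zero on functions which do not vanish at $\eta$. So it extends to $\sO_{X,\eta}$, and $v_*\ge v_{\eta,a}$. For any $N\ge1$, an arbitrary $f\in\sO_{X,\eta}$ is, up to a unit, congruent modulo $\fm_\eta^N$ to a (possibly empty) sum of the type just treated. Writing $a_{\min}=\inf_{i\in J}a_i>0$, we obtain
\[
\min(v_*(f),Na_{\min})=\min(m,Na_{\min})\le v_{\eta,a}(f).
\]
As $N$ is arbitrary, $v_*=v_{\eta,a}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:chart}, $V(X,Z)$ is covered by finitely many closed subsets $V(U,Z\cap U)$, where $U$ has a logarithmic chart. The map preserves each of them. Its definition involves neither a chart nor the base ring, so it is well defined and commutes with automorphisms. It is continuous for $t>0$ by Proposition \ref{prop:flow}.

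Let us check that, for $f\in\sO(U)$, the function $(v',t)\mapsto v'_t(f)$ is continuous at $(v,0)$. If $v_0(f)<s$, then $v_{t_0}(f)<s$ for some $t_0>0$ by Lemma \ref{lem:limit}. Hence $v'_t(f)\le v'_{t_0}(f)<s$ for $t\le t_0$ and $v'$ near $v$.

Suppose next that $v_0(f)>s$. With $P$, $\eta$, $J$ as before, we have $f\in\mathfrak b\,\sO_{X,\eta}$, where $\mathfrak b$ is generated by finitely many monomials in the $x_i$, $i\in J$, and $v(\mathfrak b)>s$. If $v'$ is near $v$, then $v'(\mathfrak b)>s$. Moreover $v'$ is positive on the prime ideal of $P$, so that its center $P'$ is a specialization of $P$, and hence of $\eta$. The associated primes of $\sO_{X,P'}/\mathfrak b$ are generated by subsets of $\{x_i\}_{i\in J}$, so this ring injects into $\sO_{X,\eta}/\mathfrak b$. Therefore $f\in\mathfrak b\,\sO_{X,P'}$, and $v'_t(f)\ge v'(\mathfrak b)>s$ for all $t\ge0$. This proves the continuity.

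The last assertion of the theorem follows from (\ref{eq:basic}), (\ref{eq:mono}) and Lemma \ref{lem:limit}. If $v$ lies in the skeleton, then $v=v_0\le v_t\le v$, so that $v$ is fixed for all $t$.
\end{proof}

\begin{rem}\label{rem:dual}
Suppose that $Z=D$, and fix positive integers $N_i$. Write $v(D_i)$ for the value of a local equation of $D_i$. The slice $\sum N_iv(D_i)=1$ of $V(X,D)$ is compact, and it is preserved by the retraction. Sending $v$ to the point with barycentric coordinates $N_iv(D_i)$, in the cell of the smallest stratum containing its center, gives a continuous map from the slice to $\Delta(D)$. This map is bijective on the part of the skeleton lying in the slice, which is compact. So this part of the skeleton is homeomorphic to $\Delta(D)$.
\end{rem}

\begin{cor}\label{cor:model}
Let $K$ and $X$ be as in Problem \ref{prob:main}, with residue characteristic $p>0$. Then $\Sk(X)$ is a strong deformation retract of $X_K^{\rm an}$.
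\end{cor}

\begin{proof}
Let $\pi$ be a uniformizer, let $\sum N_iD_i$ be its divisor, and take $Z=D=\bigcup D_i$. Since $X$ is proper, $X_K^{\rm an}$ is the slice $v(\pi)=\sum N_iv(D_i)=1$ of $V(X,D)$. Its intersection with the skeleton is $\Sk(X)$. Now apply Theorem \ref{thm:main} and Remark \ref{rem:dual}.
\end{proof}

For the local statement we take $D$ to be empty, so that no choice of parameters is involved.

\begin{thm}\label{thm:link}
Let $(A,\fm)$ be a regular local ring of positive dimension and of residue characteristic $p$. Then the map $(v,t)\mapsto v_t$, for $t\in[1,\infty]$, is an ${\rm Aut}(A)$-equivariant strong deformation retraction of $\NL(A)$ onto the order valuation $\ord_\fm$.
\end{thm}

\begin{proof}
By (\ref{eq:basic}) and (\ref{eq:mono}), we have $v_t(\fm)=1$ for $t\ge1$. The map is equivariant by its definition, and continuous by Propositions \ref{prop:chart}(1) and \ref{prop:flow}.

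Let us compute $v_1$ by means of the ring $T_0$ in the proof of Lemma \ref{lem:generic}. Since $v(x_i)\ge1=v(\tau)$ for the parameters $x_1,\dots,x_d$, we have
\[
\psi(x_i)=[\tau]\bigl([x_i^\flat/\tau]+Y_i\bigr).
\]
Let $f\in A$ have order $m$, and write $f=\sum_{|\beta|=m}e_\beta x^\beta$, where some $e_\beta$ is a unit. The image of $f$ in $T_0$ is $[\tau]^m$ times an element whose image in $\kappa[Y]$ has homogeneous part $\sum\overline{\chi(e_\beta)}\,Y^\beta\neq0$ in degree $m$. Thus $v_1(f)=m$, that is, $v_1=\ord_\fm$. By (\ref{eq:mono}), the point $\ord_\fm$ is fixed throughout.
\end{proof}

For a Noetherian local domain $B$, let $\NL^\circ(B)\subset\NL(B)$ be the subspace of valuations, that is, of those $v$ which are finite on $B\setminus\{0\}$.

\begin{cor}\label{cor:dual}
Let $Y\to\Spec B$ be as in Theorem \ref{thm-int:link}(2), with reduced closed fiber $D$. Then $\Delta(D)$ is homotopy equivalent to $\NL^\circ(B)$. If $B=A^G$ for a finite group $G$ acting on a regular local ring $A$, then $\Delta(D)$ is contractible.
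\end{cor}

\begin{proof}
By the valuative criterion of properness, the real valuations of the function field which are centered in $D$ are exactly those centered at the closed point of $\Spec B$. On this set, both $V(Y,D)$ and $V(B,\fm_B)$ induce the topology of pointwise convergence on the function field. By rescaling, $\NL^\circ(B)$ is therefore homeomorphic to the set of these valuations with $\sum v(D_i)=1$. This set contains $\Delta(D)$ by Remark \ref{rem:dual}. It is preserved by the retraction of Theorem \ref{thm:main}, because $v_t\le v$. The first assertion follows.

Suppose that $B=A^G$. Then $A$ is integral over $B$, and $\fm_BA$ is primary to the maximal ideal of $A$. So $v\mapsto v|_B/v(\fm_B)$ is a continuous map $\NL(A)\to\NL(B)$ of compact Hausdorff spaces, and in particular a closed map. The preimage of $\NL^\circ(B)$ is $\NL^\circ(A)$. Every valuation of the fraction field of $B$ extends to that of $A$, and its extensions form one $G$-orbit. Hence $\NL^\circ(B)$ is homeomorphic to $\NL^\circ(A)/G$. The contraction of Theorem \ref{thm:link} preserves $\NL^\circ(A)$ and commutes with $G$, so it descends to a contraction of $\NL^\circ(B)$.
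\end{proof}

\end{document}
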